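# The Hardcore Lemma with Quantum Side Information

Claude

*Autonomous unpublished manuscript*

**Abstract.** Impagliazzo's Hardcore Lemma implies that a bit that is hard to guess from classical side information is indistinguishable from a bit that is equally hard to guess information-theoretically. The same equivalence between unpredictability and pseudoentropy holds for every secret of logarithmic length. We determine the alphabet sizes for which it survives when the side information is a quantum state.

For a secret bit, the equivalence holds, with the optimal constant and a polynomial loss in circuit size. For every fixed alphabet of three or more values, it fails unless the counting hierarchy collapses.

We also state the positive result without a hardness assumption, in the style of Casacuberta, Dwork, and Vadhan. For an arbitrary state, we construct a low-complexity simulator together with a low-complexity predictor that certifies its entropy. As consequences, against circuits with quantum advice, we obtain a tight XOR lemma and extraction of pseudorandom bits at the optimal rate.

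## 1 Introduction

We study whether a secret that is computationally hard to guess from a quantum state can be treated as though it were truly uncertain. We first recall the classical answer and one proof of it.

### 1.1 The Hardcore Lemma and multicalibration

Let $X$ be a bit and $B$ classical side information, and suppose that every small circuit that guesses $X$ from $B$ errs with probability at least $\delta$. The Hardcore Lemma [Imp95], with Holenstein's optimal constant [Hol05], provides an event of probability $2\delta$ on which $X$ looks uniform.

Rerandomizing $X$ on this event gives a pair that is indistinguishable from $(X,B)$, and on which even unbounded predictors err with probability $\delta$. Thus *unpredictability implies pseudoentropy*. Vadhan and Zheng extended this implication to alphabets of polynomial size [VZ12, Zhe14].

Casacuberta, Dwork, and Vadhan [CDV24] derived such results from multicalibration [HKRR18], which strengthens the Regularity Lemma of [TTV09]. For an arbitrary pair $(X,B)$, multicalibration partitions the values of $B$ into efficiently recognizable pieces, on each of which $X$ looks like a coin of fixed bias. The best predictor for the resulting simulated pair is efficient: it finds the piece and outputs the likelier value. Hardness is used only at the end, to bound the success of this one predictor.

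Theorem 1.1 below takes its form from [CDV24]: it gives the simulator and the predictor together, without any hardness assumption, and lets the predictor certify the entropy of the simulator.

### 1.2 Quantum side information

If $B$ is quantum, there is no domain to partition, and a hardcore event need not exist. For example, let $B$ be $|0\rangle$ when $X=0$ and $|+\rangle$ when $X=1$. Every predictor errs with constant probability, yet one fixed measurement succeeds with probability $\cos^2(\pi/8)$ on every sub-ensemble. It is therefore the pseudoentropy form of the lemma that one can hope to prove.

Chen, Chung, Lai, Vadhan, and Wu [CCL+17] defined quantum versions of HILL pseudoentropy and guessing pseudoentropy, and left open many of the relations among such notions. They also identified a barrier. Classical proofs run a test repeatedly on one input and threshold the result, and this *gap amplification* is impossible for quantum inputs. Later work developed quantum unpredictability as a separate notion [AA25, AHRA25].

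For long secrets, one-way permutations separate the two notions even classically (see [AHRA25]), so the question concerns short secrets. To our knowledge it was open even for one bit. Recent generalizations of the Hardcore Lemma treat other losses and alphabets [HV25, GPT26], or quantum circuits [BS26], but all concern classical inputs.

### 1.3 Our contributions

**The Quantum Hardcore Lemma (QHCL) and QHCL++.** As in [CDV24], the suffix ++ marks a statement with no hardness assumption.

**Theorem 1.1 (QHCL++, informal).** *For every state $\rho$ of a bit $X$ and a quantum register $B$, there are a low-complexity predictor $M$ and a low-complexity simulator with the following properties. The simulator turns copies of $\rho_B$ into a state $\sigma$ indistinguishable from $\rho$. No measurement, however complex, guesses $X$ on $\sigma$ better than $M$ does on $\rho$.*

**Theorem 1.2 (QHCL, informal).** *Let $B$ have $n$ qubits. If circuits of size $s\cdot\mathrm{poly}(n,1/\epsilon)$ guess $X$ with probability at most $1-\delta$, then $\rho$ is $\epsilon$-indistinguishable, by circuits of size $s$, from a state with guessing probability at most $1-\delta$. This holds both with and without quantum advice.*

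**Hardness amplification.** Against circuits with quantum advice, we show that the XOR of $k$ bits, each predictable with advantage $\beta=1-2\delta$, is predictable with advantage at most $\beta^k$ up to an arbitrary inverse polynomial. Bostanci, Qian, Spooner, and Yuen [BQSY24] proved the bound $\beta^{k/2}$, by a reduction that has the merit of being uniform. We also show that hashing extracts $(2\delta-o(1))k$ pseudorandom bits. Both bounds are optimal.

**Larger alphabets.** The restriction to one bit is necessary.

**Theorem 1.3 (informal).** *If unpredictability implies pseudoentropy, with polynomial loss, for secrets that take three values, then $\mathsf{PSPACE}=\mathsf{NP}^{\mathsf{PP}}$.*

Under the same non-collapse assumption, the multiclass results of [CDV24] therefore have no quantum counterpart of polynomial complexity.

### 1.4 Proof techniques

By the min-max theorem, it suffices to handle one weighted test at a time. Such a test is a pair of Hermitian operators $A_0,A_1$, and we want an efficient measurement with $M_0\succeq A_0$ and $M_1\succeq A_1$. Classically, one takes positive parts pointwise. This fails for operators, because the positive part of $A$ is not a least upper bound of $A$ and $0$.

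Instead, we place $A_0$ and $A_1$ alternately on the edges of a short path, which gives a block tridiagonal operator $J$. If $J\preceq I$, Gaussian elimination along the path produces the measurement. Each pivot is determined by one well-conditioned matrix inverse, so no deep recursion is needed. If instead $\rho_B$ has noticeable weight above eigenvalue $1$ of $J$, filtering to that part produces a simulator. We transform eigenvalues of operators, never acceptance probabilities, so the barrier of [CCL+17] does not apply.

The path appears because a word in two reflections can only alternate. Three reflections suffice to encode an arbitrary prover in an interactive proof, and this gives Theorem 1.3.

### 1.5 Organization of the paper

Section 2 gives definitions and the interpolation lemma on which the positive results rest. Section 3 proves QHCL++ and QHCL, Section 4 gives the applications, and Section 5 treats larger alphabets. Routine circuit constructions are in Appendix A.

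## 2 Notation and Preliminaries

Logarithms are base 2, and $B$ is a register of $n\ge1$ qubits. A *cq-state* with alphabet size $L$ is a tuple $\rho=(\rho_x)_x$ of $L$ positive semidefinite operators on $B$ with total trace $1$. We write $\rho_B=\sum_x\rho_x$. For a tuple $A$ of Hermitian operators, let
$$\langle A,\rho\rangle=\sum_x\operatorname{Tr}A_x\rho_x .$$
A *POVM* is a tuple $M$ with $M_x\succeq0$ and $\sum_xM_x=I$. The *guessing probability* satisfies [KRS09]
$$P_g(\rho):=\max_{M\text{ POVM}}\langle M,\rho\rangle=\min\{\operatorname{Tr}\tau:\ \tau\succeq\rho_x\text{ for all }x\}.\tag{2.1}$$
We use (2.1) for unnormalized tuples as well. The function $P_g$ is convex and homogeneous. For a cq-state it is at least $1/L$, and $-\log P_g$ is the conditional min-entropy. When $L=2$, it equals $\frac12(1+\|\rho_0-\rho_1\|_1)$. Until Section 5 we take $L=2$.

We use the matrix Hoeffding bound [Tro12] in the following form. Any convex combination of operators $0\preceq Y\preceq I$ in dimension $D$ is within $\xi$, in operator norm, of an average of $O(\xi^{-2}\log 2D)$ of them.

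### 2.1 Hardness and indistinguishability notions

Circuits are nonuniform and consist of arbitrary two-qubit gates. Their *size* counts gates and qubits. In the model with *quantum advice*, some ancillas may start in an arbitrary state.

A *test* is a circuit on $XB$ with one output bit. It accepts $\rho$ with probability $\langle F,\rho\rangle$, for a tuple with $0\preceq F_x\preceq I$. A *predictor* is a circuit on $B$ that outputs a guess, and we identify it with its POVM.

We call $\rho$ *$(t,\delta)$-hard* if $\langle M,\rho\rangle\le1-\delta$ for every predictor $M$ of size $t$. States $\rho,\sigma$ are *$(\mathcal F,\epsilon)$-indistinguishable* if $|\langle F,\rho-\sigma\rangle|\le\epsilon$ for all $F\in\mathcal F$. We write $(s,\epsilon)$ when $\mathcal F$ consists of all tests of size $s$. As in the relaxed HILL entropy of [CCL+17], we do not require $\sigma_B=\rho_B$.

**Lemma 2.1.** *If $p\ge1/2$ and $P_g(\sigma)\le p+\xi$, then flipping $X$ with a suitable probability gives a state $\sigma'$ with $P_g(\sigma')\le p$. No test distinguishes $\sigma'$ from $\sigma$ with advantage above $\xi$.*

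*Proof.* Flipping with probability $\nu\le1/2$ lowers $P_g$ by exactly $\nu\|\sigma_0-\sigma_1\|_1$, and $\nu=1/2$ lowers it to $1/2$. The acceptance probability of $F$ changes by $|\nu\operatorname{Tr}(F_0-F_1)(\sigma_0-\sigma_1)|\le\nu\|\sigma_0-\sigma_1\|_1$. ∎

### 2.2 Efficient operators

Fix a size bound $s>n$ and a parameter $\kappa>n$.

**Definition 2.2.** An operator $Y$ is *efficient* if there is a number $a=\mathrm{poly}(\kappa)$ with $a\ge\|Y\|$ such that, for every $\zeta\in(0,1)$, some unitary circuit $U$ of size $s\cdot\mathrm{poly}(\kappa,1/\zeta)$ satisfies
$$\|a\langle0|U|0\rangle-Y\|\le\zeta .$$
Here $|0\rangle$ is the all-zero state of the ancillas. We call $U$ a *block encoding* of $Y$.

**Lemma 2.3.**

1. *The operators $F_x$ of a test of size $s$ are efficient. Efficiency is preserved by:*
   - *products of two operators;*
   - *linear combinations with $\mathrm{poly}(\kappa)$ terms and coefficients of magnitude $\mathrm{poly}(\kappa)$;*
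   - *tensoring with a matrix of dimension and norm $\mathrm{poly}(\kappa)$;*
   - *taking a block with respect to a register of dimension $\mathrm{poly}(\kappa)$.*
2. *If $Y$ is Hermitian and efficient, and $f:\mathbb R\to\mathbb R$ has $|f(0)|$ and Lipschitz constant at most $\mathrm{poly}(\kappa)$, then $f(Y)$ is efficient.*
3. *If $0\preceq Y\preceq I$ is efficient, then some circuit of size $s\cdot\mathrm{poly}(\kappa,1/\zeta)$ has acceptance operator within $\zeta$ of $Y$.*

The proof is in Appendix A. Every operator below is obtained by a bounded number of layers of these operations, so all polynomials are universal.

The constructions use tests only as subroutines, possibly controlled or inverted. They therefore remain valid for circuits with oracle gates, where an oracle gate is charged for its number of wires.

### 2.3 An efficient interpolation lemma

Fix $m\ge1$, let $d=2m+1$, and let $e_1,\dots,e_d$ be the standard basis of $\mathbb C^d$. For $1\le j\le2m$, put $u_j=(e_j+e_{j+1})/\sqrt2$ and $b(j)=j\bmod2$. Define
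$$P_b=\sum_{j:\,b(j)=b}u_ju_j^\dagger,\qquad J(A)=A_0\otimes P_0+A_1\otimes P_1 .$$
Each $P_b$ is a projection. If any POVM satisfies $M_b\succeq A_b$ for both $b$, then $J(A)\preceq(M_0+M_1)\otimes I=I$. The next lemma is an efficient approximate converse.

**Lemma 2.4 (Interpolation).** *Let $A_0,A_1$ be efficient Hermitian operators, let $m=\mathrm{poly}(\kappa)$, and suppose that $J(A)\preceq I$. Then there is a POVM $(M_0,M_1)$ of efficient operators with $(1+2/m)M_b\succeq A_b$ for $b=0,1$.*

*Proof.* Put $\lambda=1+1/m$ and $\Gamma=\lambda I-J(A)\succeq I/m$. Let $C_j=A_{b(j)}/2$ for $1\le j\le 2m$, and $C_0=C_d=0$. The operator $\Gamma$ is block tridiagonal, with
$$\Gamma_{jj}=\lambda I-C_{j-1}-C_j,\qquad\Gamma_{j,j+1}=\Gamma_{j+1,j}=-C_j .$$
Let $\Gamma^{(j)}\succeq I/m$ be its leading $j\times j$ block submatrix. Let $G_j\succ0$ be the $(j,j)$ block of $(\Gamma^{(j)})^{-1}$, and let $S_j=G_j^{-1}$. The Schur complement formula gives
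$$S_1=\lambda I-C_1,\qquad S_{j+1}=\lambda I-C_j-C_{j+1}-C_jG_jC_j\quad(1\le j\le2m).\tag{2.2}$$

For $1\le j\le2m$, define $E_j=\frac12(S_j+2C_j+C_jG_jC_j)$. Expanding the products below shows that
$$E_j=\tfrac12(S_j+C_j)G_j(S_j+C_j)\succeq0,$$
$$E_j-A_{b(j)}=\tfrac12(S_j-C_j)G_j(S_j-C_j)\succeq0 .$$
Put $R_j=S_j+C_j$. By (2.2), $2E_j=\lambda I+R_j-R_{j+1}$. Since $R_1=\lambda I$ and $R_d=S_d\succ0$, the sum telescopes:
$$\sum_{j=1}^{2m}2E_j\preceq(2m+1)\lambda I .$$
Let $\bar E_b$ be the average of the $m$ operators $E_j$ with $b(j)=b$. Then $\bar E_b\succeq0$ and $\bar E_b\succeq A_b$, and
$$\bar E_0+\bar E_1\preceq\left(1+\tfrac1{2m}\right)\left(1+\tfrac1m\right)I\preceq\left(1+\tfrac2m\right)I .$$
Hence $M_0=\bar E_0/(1+2/m)$ and $M_1=I-M_0$ form a POVM with the required inequalities.

For efficiency, we do not unroll (2.2). Each $G_j$ is a block of $f(\Gamma^{(j)})$, where $f(y)=1/\max(y,1/m)$ is $m^2$-Lipschitz, so $G_j$ is efficient. One use of (2.2) expresses $S_j$ through $G_{j-1}$. Thus every $E_j$ is efficient, with polynomials independent of $j$, and so are $M_0$ and $M_1$. ∎

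## 3 The Quantum Hardcore Lemma

### 3.1 Predicting or simulating

We first remove the hypothesis $J(A)\preceq I$. Either it can be enforced at little cost on $\rho$, or its failure can be exploited.

**Lemma 3.1.** *Let $A_0,A_1$ be efficient Hermitian operators, let $\rho$ be a cq-state, and let $\eta=1/\mathrm{poly}(\kappa)\in(0,1)$. At least one of the following holds.*

1. *Some predictor $M$ of size $s\cdot\mathrm{poly}(\kappa)$ has $\langle M,\rho\rangle\ge\langle A,\rho\rangle-\eta$.*
2. *Some circuit of size $s\cdot\mathrm{poly}(\kappa)$ turns $\mathrm{poly}(\kappa)$ copies of $\rho_B$ into a cq-state $\sigma$ with $P_g(\sigma)\le\langle A,\sigma\rangle+\eta$.*

*Proof.* Let $\alpha=\mathrm{poly}(\kappa)$ bound $1$, $\|A_0\|$, and $\|A_1\|$. Put $m=\lceil8/\eta\rceil$ and $\theta=(\eta/8\alpha)^2$. Define the efficient operators
$$K=(J(A)-I)_+,\qquad N=d\cdot\operatorname{Tr}_2K,$$
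where $(\cdot)_+$ is the positive part and $\operatorname{Tr}_2$ traces out $\mathbb C^d$.

For $v=\sum_iv_i\otimes e_i$, the triangle and Cauchy–Schwarz inequalities give
$$\langle v,Kv\rangle\le d\sum_i\langle v_i,K_{ii}v_i\rangle\le\sum_i\langle v_i,Nv_i\rangle .$$
Thus $K\preceq N\otimes I$, and $J(A)\preceq(I+N)\otimes I$.

*Case 1: $\operatorname{Tr}\rho_BN\le\theta$.* Let $W=(I+N)^{-1/2}$ and $A'_b=WA_bW$. These operators are efficient, and $J(A')\preceq I$. We have $(I-W)^2\preceq N$ and
$$A_b-A'_b=(I-W)A_b+WA_b(I-W).$$
By Cauchy–Schwarz,
$$|\langle A-A',\rho\rangle|\le2\alpha\sum_b\sqrt{\operatorname{Tr}\rho_bN}\,\sqrt{\operatorname{Tr}\rho_b}\le2\alpha\sqrt\theta=\eta/4 .$$
Lemma 2.4, applied to $A'$, gives an efficient POVM with
$$\langle M,\rho\rangle\ge\langle A',\rho\rangle-2/m\ge\langle A,\rho\rangle-\eta/2 .$$
Implementing it to within $\eta/2$ by Lemma 2.3(3) proves the first alternative.

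*Case 2: $\operatorname{Tr}\rho_BN>\theta$.* Let $\omega_0=\rho_B\otimes I/d$ and $\omega=K\omega_0K$. Since $\operatorname{Tr}K\omega_0>\theta/d^2$, Cauchy–Schwarz gives $\operatorname{Tr}\omega>\theta^2/d^4$. Since $K(J(A)-I)K=K^3\succeq0$, we also have $\operatorname{Tr}J(A)\omega\ge\operatorname{Tr}\omega$. Define
$$\tilde\sigma_b=\operatorname{Tr}_2\big[(I\otimes P_b)\,\omega\,(I\otimes P_b)\big],\qquad z=\operatorname{Tr}\tilde\sigma_0+\operatorname{Tr}\tilde\sigma_1 .$$
Each $\tilde\sigma_b$ is dominated by $\operatorname{Tr}_2\omega$. By (2.1),
$$P_g(\tilde\sigma)\le\operatorname{Tr}\omega\le\operatorname{Tr}J(A)\omega=\langle A,\tilde\sigma\rangle\le\alpha z .$$
So $z\ge1/\mathrm{poly}(\kappa)$, and the state $\sigma^*=\tilde\sigma/z$ satisfies $P_g(\sigma^*)\le\langle A,\sigma^*\rangle$.

To prepare $\sigma^*$, choose a uniform bit $b$ and form $\omega_0$ from one copy of $\rho_B$. Apply a block encoding of $(I\otimes P_b)K$, with the same normalization $a$ for both $b$. If its ancillas are measured to be zero, output $b$ and $B$.

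The unnormalized output is $\tilde\sigma/(2a^2)$, up to an inverse polynomial error of our choice. Repeating on $\mathrm{poly}(\kappa)$ fresh copies until the first success therefore gives a state $\sigma$ with $\sum_b\|\sigma_b-\sigma^*_b\|_1\le\eta/(1+\alpha)$. This proves the second alternative. ∎

### 3.2 The QHCL++ Theorem

**Theorem 3.2 (QHCL++).** *Let $\rho$ be any cq-state of a bit, let $\mathcal F$ be a finite nonempty family of tests of size $s$, and let $\epsilon\in(0,1)$. There are a predictor $M$ of size $s\cdot\mathrm{poly}(n,1/\epsilon)$ and a cq-state $\sigma$ such that:*

1. *$\sigma$ is $(\mathcal F,\epsilon)$-indistinguishable from $\rho$;*
2. *$P_g(\sigma)\le\langle M,\rho\rangle$;*
3. *a circuit of size $\mathrm{poly}(s,1/\epsilon,\log|\mathcal F|)$ prepares $\sigma$ from $\mathrm{poly}(n,1/\epsilon)$ copies of $\rho_B$.*

**Interpretation of QHCL++.** The predictor $M$ plays the role of the majority vote on the pieces of a multicalibrated partition. Its success on the real state bounds the success of every measurement on the simulated state. Its size does not depend on $|\mathcal F|$, which will matter for quantum advice.

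*Proof.* Close $\mathcal F$ under $F\mapsto I-F$. Put $\kappa=(n+1)/\epsilon$, $\Lambda=2/\epsilon$, and $\eta=\epsilon/14$. By the matrix Hoeffding bound, there is $r=\mathrm{poly}(\kappa)$ such that every $F\in\operatorname{conv}\mathcal F$ is within $\eta/\Lambda$ of an average $\hat F$ of $r$ members of $\mathcal F$.

Apply Lemma 3.1 to tuples of the form $A_b=\Lambda\hat F_b-cI$ with $|c|\le\Lambda+2$. Its size bounds are the same for all such tuples. Let $M$ be a best predictor for $\rho$ within the first bound; one exists by compactness. Put $p=\langle M,\rho\rangle\ge1/2$. Call a state *basic* if it is prepared from copies of $\rho_B$ within the second bound. Define
$$\Phi(\sigma,F)=P_g(\sigma)+\Lambda\langle F,\rho-\sigma\rangle .$$

Fix $F\in\operatorname{conv}\mathcal F$, and choose $c=\Lambda\langle\hat F,\rho\rangle-p-2\eta$. Then $\langle A,\rho\rangle=p+2\eta$, so the first alternative of Lemma 3.1 would contradict the choice of $M$. The second gives a basic $\sigma$ with $\Phi(\sigma,\hat F)\le p+3\eta$, and hence $\Phi(\sigma,F)\le p+5\eta$.

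The function $\Phi$ is bounded and affine in $F$. By the min-max theorem, some finitely supported distribution on basic states has $\mathbb E\,\Phi(\sigma,F)\le p+6\eta$ for all $F\in\mathcal F$. By Hoeffding's inequality and a union bound, the uniform distribution on some $O(\Lambda^2\eta^{-2}\log2|\mathcal F|)$ basic states achieves $p+7\eta$.

Let $\bar\sigma$ be the average of these states, and let $\Delta=\max_{F\in\mathcal F}|\langle F,\rho-\bar\sigma\rangle|$. Convexity of $P_g$ and closure under complement give
$$P_g(\bar\sigma)+\Lambda\Delta\le p+\epsilon/2 .$$
Since $P_g(\bar\sigma)\ge1/2$ and $p\le1$, we get $\Delta\le1/\Lambda=\epsilon/2$. We also get $P_g(\bar\sigma)\le p+\epsilon/2$. Lemma 2.1 now yields $\sigma$. Its circuit chooses one of the basic states at random, prepares it, and flips $X$ with the appropriate probability. ∎

### 3.3 Recovering QHCL from QHCL++

**Theorem 3.3 (QHCL).** *For all $s>n$ and $\epsilon\in(0,1)$, there is $t=s\cdot\mathrm{poly}(n,1/\epsilon)$ such that the following holds. Every $(t,\delta)$-hard cq-state $\rho$ of a bit is $(s,\epsilon)$-indistinguishable from a cq-state $\sigma$ with $P_g(\sigma)\le1-\delta$.*

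*Moreover, a circuit of size $\mathrm{poly}(s,1/\epsilon)$ prepares $\sigma$ from copies of $\rho_B$. Apart from this last assertion, the theorem also holds when both predictors and tests have quantum advice.*

The constant is optimal. Indeed, if such a $\sigma$ exists, then $\rho$ is $(s-O(1),\delta-\epsilon)$-hard.

*Proof.* Without advice, rounding gates gives an $\epsilon/8$-net $\mathcal F$ of the tests of size $s$, with $\log|\mathcal F|=O(s\log(s/\epsilon))$. Apply Theorem 3.2 with error $\epsilon/2$. Hardness gives $\langle M,\rho\rangle\le1-\delta$, which completes this case.

With advice, the tuples $F$ still form a bounded set in a finite-dimensional space, so there is a finite $\epsilon/8$-net $\mathcal F$. Purify and pad the advice of each member to a state $|\psi\rangle$ on $w=2s+1$ qubits that is orthogonal to $|0^w\rangle$. Put
$$|\phi\rangle=(|0^w\rangle-|\psi\rangle)/\sqrt2,\qquad V=I-2|\phi\rangle\langle\phi| .$$
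Then $V|0^w\rangle=|\psi\rangle$, so each member of $\mathcal F$ is an advice-free test of size $O(s)$ with one oracle gate. Theorem 3.2, with error $\epsilon/2$, gives $\sigma$ and an oracle predictor $M$. Each oracle gate costs at least $w$, so $M$ makes $q=\mathrm{poly}(n,1/\epsilon)$ oracle calls.

We simulate each call using $\ell$ fresh copies of the relevant $|\phi\rangle$ as advice, following [JLS18]. Apply $I-2\Pi$ to the target and the copies, where $\Pi$ projects onto the vectors invariant under cyclic shifts of the $\ell+1$ registers. If $\ell+1$ is a power of two, this reflection and its controlled version take $w\cdot\mathrm{poly}(\ell)$ gates.

The simulation is exact on the target $|\phi\rangle$. For a unit vector $|\chi\rangle$ orthogonal to $|\phi\rangle$,
$$\big\|\Pi\,|\chi\rangle|\phi\rangle^{\otimes\ell}\big\|=(\ell+1)^{-1/2}.$$
Each call therefore has error at most $2/\sqrt{\ell+1}$.

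Taking $\ell=O(q^2/\epsilon^2)$ gives a predictor with advice, of size $s\cdot\mathrm{poly}(n,1/\epsilon)$, whose success is at least $\langle M,\rho\rangle-\epsilon/4$. Hardness implies $P_g(\sigma)\le1-\delta+\epsilon/4$, and Lemma 2.1 removes the last term. The total distinguishing advantage is at most $\epsilon/4+\epsilon/2+\epsilon/4=\epsilon$. ∎

### 3.4 Earlier instances of these techniques

Kavruk [Kav12] proved a qualitative form of Lemma 2.4. If some operator lies strictly above two given operators and strictly below two others, then such an operator exists in the unital C\*-algebra that the four generate. He also showed that the version with three upper bounds, at all matrix levels, characterizes the weak expectation property. His results carry no complexity bounds, but they suggested the boundary between two and three values.

Our use of Schur complements resembles Dritschel's proof of the operator Fejér–Riesz theorem [Dri04]. The min-max step goes back to [Imp95], and quantum versions appear in [CCL+17]. Singular value transformation was applied to hardness amplification in [BQSY24].

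## 4 Hardness Amplification

In this section all circuits may have quantum advice.

**Theorem 4.1.** *There is a constant $C$ such that the following holds for $\epsilon\in(0,1/2)$. Let $\rho$ be $(t,\delta)$-hard, for a suitable $t=\mathrm{poly}(s,n,k,1/\epsilon)$. Consider $k$ independent copies of $\rho$, with bits $X^k=(X_1,\dots,X_k)$ and registers $B^k$.*

1. *A circuit of size $s$ guesses $X_1\oplus\dots\oplus X_k$ from $B^k$ with probability at most $\frac12+\frac12(1-2\delta)^k+\epsilon$.*
2. *Let $1\le u\le2\delta k-C\sqrt{k\log(1/\epsilon)}$, and let $G$ be a uniform $u\times k$ matrix over $\mathbb F_2$. Then $(G,GX^k,B^k)$ is $(s,3\epsilon)$-indistinguishable from $(G,U,B^k)$, where $U$ is an independent uniform string.*

To see that both parts are tight, let $X$ be uniform, and let $B$ reveal $X$ with probability $1-2\delta$ and be an erasure symbol otherwise. The bound in Part 1 is attained. In Part 2, $GX^k$ lies in a known affine space of dimension about $2\delta k$ at most.

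*Proof.* Apply Theorem 3.3 with error $\epsilon/k$ and test size $s+\mathrm{poly}(k,n)$. We obtain $\sigma$ with $\|\sigma_0-\sigma_1\|_1\le1-2\delta$. Replace the copies of $\rho$ by copies of $\sigma$ one at a time, supplying the other coordinates as advice. This changes the acceptance probability in each experiment of the theorem by at most $\epsilon$.

(1) On $\sigma^{\otimes k}$, the guessing probability of the parity is
$$\tfrac12\left(1+\|(\sigma_0-\sigma_1)^{\otimes k}\|_1\right)\le\tfrac12\left(1+(1-2\delta)^k\right).$$

(2) We use three known facts.

- The Holevo information of two equiprobable states, in bits, is at most their trace distance [BH09].
- For a classical bit $X$ and $k\ge C_0\log(1/\xi)$, the $\xi$-smooth min-entropy satisfies $H^\xi_{\min}(X^k|B^k)\ge kH(X|B)-C_0\sqrt{k\log(1/\xi)}$, for a universal $C_0$ [TCR09].
- Two-universal hashing to $u$ bits has error at most $2\xi+2^{(u-H^\xi_{\min}(X^k|B^k))/2}$ in trace distance, given the hash function and $B^k$ [TSSR11].

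Let $R$ be an independent uniform bit. On $\sigma$, the bit $X\oplus R$ is uniform, and the two conditional states of $BR$ have trace distance $\|\sigma_0-\sigma_1\|_1$. The first fact gives
$$H(X|B)_\sigma=H(X\oplus R\,|\,BR)\ge2\delta .$$
The assumption $u\ge1$ forces $k\ge C^2\log(1/\epsilon)$. For large enough $C$, the other two facts with $\xi=\epsilon/4$ show that the real and ideal experiments on $\sigma^{\otimes k}$ are $\epsilon$-close. Returning to $\rho^{\otimes k}$ in both experiments costs $2\epsilon$. ∎

## 5 Larger Alphabets

### 5.1 The statement

**Definition 5.1.** Let $\mathrm{HC}(L)$ be the assertion that there is a polynomial $Q$ with the following property, for all $n,s,\epsilon,p$ and all cq-states $\rho$ with alphabet size $L$. If no predictor of size $Q(n,s,1/\epsilon)$ succeeds on $\rho$ with probability above $p$, then $\rho$ is $(s,\epsilon)$-indistinguishable from a cq-state $\sigma$ with $P_g(\sigma)\le p+\epsilon$.

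Theorem 3.3 proves $\mathrm{HC}(2)$. Note that $\mathrm{HC}(L)$ asks nothing about the complexity of $\sigma$.

**Theorem 5.2.** *For every fixed $L\ge3$, $\mathrm{HC}(L)$ implies $\mathsf{PSPACE}=\mathsf{NP}^{\mathsf{PP}}$, and hence a collapse of the counting hierarchy. The version of $\mathrm{HC}(L)$ with quantum advice implies $\mathsf{PSPACE}=\mathsf{QRG}(1)$, the class of problems with one-turn quantum refereed games [JW09].*

### 5.2 Encoding a prover in three reflections

**Lemma 5.3.** *Fix $L\ge3$ and a language $\mathcal L\in\mathsf{PSPACE}$. From an input $w$, one can compute in polynomial time a test $F$ and positive numbers $a,1/g\le\mathrm{poly}(|w|)$ such that, with $A_x=a(2F_x-I)$:*

- *if $w\in\mathcal L$, some cq-state $\sigma$ has $P_g(\sigma)-\langle A,\sigma\rangle\le g$;*
- *if $w\notin\mathcal L$, every cq-state $\sigma$ has $P_g(\sigma)-\langle A,\sigma\rangle\ge7g$.*

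*Proof.* The language $\mathcal L$ has a public-coin interactive proof with perfect completeness and soundness error $1/2$ [LFKN92, Sha92]. By padding, we may assume that in each of $\ell$ rounds the verifier sends one uniform bit $r_i$ and receives one bit $y_i$. We may also assume that it rejects unless $y_1=0$.

**Step 1: a circuit with three unknown reflections.** Let $Z=(Z_1,Z_2,Z_3)$ be Hermitian unitaries on a finite-dimensional space $\mathcal P$. The verifier holds $\ell$ coin qubits and $\ell$ answer qubits, all initially zero. Round $i$ consists of four steps:

1. Apply a Hadamard gate to coin qubit $i$, then apply $Z_3$ controlled on that qubit.
2. Apply $Z_1$.
3. Apply $|+\rangle\langle+|\otimes I+|-\rangle\langle-|\otimes Z_3$, where the first factor is answer qubit $i$.
4. Apply $Z_2$.

Append identity steps so that the number $T$ of steps is one less than a power of two. Step $t$ is a unitary of the form
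$$U_t(Z)=V_t\otimes I+V'_t\otimes Z_{x(t)},$$
with explicit $V_t,V'_t$. Let $\Pi_{\rm rej}$ project onto the rejecting transcripts.

Starting from $|0\rangle\otimes\varphi$, the final state is
$$2^{-\ell/2}\sum_{r,y}|r,y\rangle\otimes K_\ell\cdots K_1\varphi,\qquad K_i=Z_2\,\frac{I+(-1)^{y_i}Z_3}{2}\,Z_1Z_3^{r_i}.$$
We have $\sum_{y_i}K_i^\dagger K_i=I$. So the ratios $\|K_i\cdots K_1\varphi\|^2/\|K_{i-1}\cdots K_1\varphi\|^2$ are the answer probabilities of a randomized classical prover. If $w\notin\mathcal L$, the circuit therefore rejects with probability at least $1/2$, for every $Z$ and $\varphi$. The triple $Z^*=(-I,-I,-I)$ always answers $1$, so it is rejected for every $w$.

If $w\in\mathcal L$, let $\mathcal P$ consist of a counter in $\{0,\dots,2\ell\}$ and $\ell$ memory bits. For each $i$, let $Z_1$ swap the counter values $2i-2$ and $2i-1$, and let $Z_2$ swap $2i-1$ and $2i$. Let $Z_3$ act as follows.

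- At counter value $2i-2$, it flips memory bit $i$.
- At counter value $2i-1$, it multiplies by $(-1)^{y_i}$, where $y_i$ is the honest answer to the first $i$ memory bits.
- At counter value $2\ell$, it does nothing.

Starting from the all-zero state, this triple records each coin and returns the honest answer. It is accepted with certainty.

**Step 2: a clock Hamiltonian.** We use Kitaev's construction [KSV02]. Let $B$ consist of the verifier's qubits and a clock in $\{0,\dots,T\}$. Let $\Pi_{\rm in}$ project onto the nonzero strings of the verifier's qubits. For $\Psi=\sum_t|t\rangle\otimes\psi_t$, define $H(Z)$ by
$$\langle\Psi,H(Z)\Psi\rangle=\|\Pi_{\rm in}\psi_0\|^2+\sum_{t=1}^T\|\psi_t-U_t(Z)\psi_{t-1}\|^2+\|\Pi_{\rm rej}\psi_T\|^2 .$$
Then $0\preceq H(Z)\preceq4I$. A computation that accepts with certainty gives a null vector.

Suppose instead that $Z$ is rejected with probability at least $1/2$ for every $\varphi$. We claim that $H(Z)\succeq\gamma I$, where $\gamma=1/(6(T+2)^2)$.

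Let $\Psi$ be a unit vector of energy $e$. The sum $\mu$ of the $T+2$ norms above is at most $\sqrt{(T+2)e}$. Put $\chi_0=(I-\Pi_{\rm in})\psi_0$ and $\chi_t=U_t(Z)\chi_{t-1}$. By the triangle inequality, $\|\psi_t-\chi_t\|\le\mu$ for all $t$, and $\|\Pi_{\rm rej}\chi_T\|\le\mu$. The rejection bound gives $\|\chi_t\|=\|\chi_0\|\le\sqrt2\mu$. Hence
$$1=\sum_t\|\psi_t\|^2\le(T+1)(1+\sqrt2)^2\mu^2\le6(T+2)^2e,$$
which proves the claim.

Because each $U_t(Z)$ is unitary, $H(Z)$ is affine in $Z$. Write $Z_x=2P_x-I$, where $P_1,P_2,P_3$ now denote arbitrary projections on $\mathcal P$. Then
$$H(Z)=H_*\otimes I-\sum_{x=1}^3D_x\otimes P_x,\qquad D_x=2\sum_{t:\,x(t)=x}\big(|t\rangle\langle t-1|\otimes V'_t+\text{h.c.}\big),$$
where $H_*\otimes I=H(Z^*)$. The claim shows that $\gamma I\preceq H_*\preceq4I$ for every $w$.

Define $A^*_x=H_*^{-1/2}D_xH_*^{-1/2}$ for $x\le3$, and $A^*_x=0$ for $x>3$. Then
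$$I-\sum_{x=1}^3A^*_x\otimes P_x=(H_*^{-1/2}\otimes I)\,H(Z)\,(H_*^{-1/2}\otimes I).\tag{5.1}$$

**Step 3: guessing probabilities.** If $w\in\mathcal L$, the left side of (5.1) has a unit null vector $\Psi$ for the honest projections. Put $\tilde\sigma_x=\operatorname{Tr}_{\mathcal P}[(I\otimes P_x)\Psi\Psi^\dagger]$ for $x\le3$, and $\tilde\sigma_x=0$ otherwise. Each $\tilde\sigma_x$ is dominated by $\operatorname{Tr}_{\mathcal P}\Psi\Psi^\dagger$, so
$$P_g(\tilde\sigma)\le1=\langle A^*,\tilde\sigma\rangle .$$
Normalizing gives a cq-state with $P_g(\sigma)-\langle A^*,\sigma\rangle\le0$.

If $w\notin\mathcal L$, then (5.1) gives $\sum_xA^*_x\otimes P_x\preceq(1-\gamma/4)I$ for all projections. By convexity, the same holds for all operators $0\preceq P_x\preceq I$.

Given $\sigma$, take an optimal $\tau$ in (2.1), and write $\sigma_x=\tau^{1/2}E_x\tau^{1/2}$ with $0\preceq E_x\preceq I$. With $\Psi=(\tau^{1/2}\otimes I)\sum_i|i\rangle|i\rangle$, we have
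$$\langle A^*,\sigma\rangle=\Big\langle\Psi,\sum_x(A^*_x\otimes E_x^{\mathsf T})\Psi\Big\rangle\le(1-\gamma/4)P_g(\sigma).$$
Thus $P_g(\sigma)-\langle A^*,\sigma\rangle\ge\gamma/(4L)$. Set $g=\gamma/(32L)$, so that this bound is $8g$.

**Step 4: the test.** The operator $H_*$ is a sum of $T+2$ terms. Each is an explicitly measurable projection or twice one. Measuring a random term gives a circuit with acceptance operator $Y=I-H_*/(2T+4)$, and hence a block encoding of $Y$ with normalization $1$. We have
$$H_*^{-1/2}=(2T+4)^{-1/2}\sum_{j\ge0}4^{-j}\binom{2j}{j}Y^j,\qquad\|Y\|\le1-\frac{\gamma}{2T+4}.$$
Polynomially many terms of this series give any inverse polynomial accuracy.

Products and linear combinations now give uniform block encodings of $A^*_x$, with a common polynomial normalization $a$ and error at most $g$. The Hadamard test, controlled on $x$, has acceptance operators $F_x=(I+A_x/a)/2$ with $\|A_x-A_x^*\|\le g$. The two conclusions follow from Step 3. ∎

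### 5.3 The collapse

*Proof of Theorem 5.2.* Fix $\mathcal L\in\mathsf{PSPACE}$, and take $F,A,a,g$ from Lemma 5.3. Apply $\mathrm{HC}(L)$ with $s$ equal to the size of $F$ and with $\epsilon=g/(1+2a)$. Let $p(\rho)$ be the best success probability on $\rho$ of a predictor of size $Q(n,s,1/\epsilon)$.

Suppose that $w\notin\mathcal L$. For every $\rho$, the state $\sigma$ provided by $\mathrm{HC}(L)$ shows that
$$p(\rho)-\langle A,\rho\rangle\ge P_g(\sigma)-\langle A,\sigma\rangle-(1+2a)\epsilon\ge6g .$$
By the min-max theorem, one mixture $M$ of such predictors has $\langle M-A,\rho\rangle\ge6g$ for all $\rho$. Sparsify it by the matrix Hoeffding bound, and compile it into a fixed universal gate set. This gives a predictor of polynomial description length with
$$\min_\rho\,\langle M-A,\rho\rangle\ge5g .$$
If $w\in\mathcal L$, then Lemma 5.3 shows that this minimum is at most $g$ for every POVM $M$.

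Given $w$ and $M$, distinguishing these two cases is a promise problem in $\mathsf{QMA}$. The verifier receives a state and measures $X$, mapping any unused encodings to a fixed symbol. With probability $1/(1+2a)$, it runs $M$ and accepts if $M$ errs. Otherwise it runs $F$. Its acceptance probability is
$$\frac{1+a-\langle M-A,\rho\rangle}{1+2a},$$
which has an inverse polynomial gap between the cases.

Since $\mathsf{QMA}\subseteq\mathsf{PP}$ [MW05], guessing $M$ places the complement of $\mathcal L$ in $\mathsf{NP}^{\mathsf{PP}}$. The class $\mathsf{PSPACE}$ is closed under complement and contains the counting hierarchy, so the first assertion follows.

With quantum advice, one player sends $M$ together with its advice, while the other simultaneously sends $\rho$. The verifier above serves as the referee, and repetition amplifies the gap. Thus $\mathsf{PSPACE}\subseteq\mathsf{QRG}(1)$, and the reverse inclusion is known [JW09]. ∎

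## 6 Conclusions & Future Work

**Uniform reductions.** Our reductions are nonuniform, and the hybrid argument of Section 4 needs quantum advice. A uniform version of Theorem 4.1 remains open.

**The size of the gap.** Theorem 5.2 conditionally rules out inverse polynomial precision for three or more values. It does not say how large the gap between unpredictability and pseudoentropy can be.

**Other entropies.** Classically, one multicalibrated simulator serves many notions of entropy at once [HV25]. We do not know whether a quantum analogue holds for von Neumann entropy, even for one bit.

## References

- [AA25] N. Avidan, R. Arnon. Quantum computational unpredictability entropy and quantum leakage resilience. arXiv:2505.13710.
- [AHRA25] N. Avidan, T. Hahn, J. Renes, R. Arnon. Fully quantum computational entropies. arXiv:2506.14068.
- [BH09] J. Briët, P. Harremoës. Properties of classical and quantum Jensen–Shannon divergence. *Phys. Rev. A* 79, 2009.
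- [BQSY24] J. Bostanci, L. Qian, N. Spooner, H. Yuen. An efficient quantum parallel repetition theorem and applications. STOC 2024.
- [BS26] J. Bartusek, I. Shalit. On the cryptographic structure required for verifying qubits. arXiv:2606.05527.
- [CCL+17] Y.-H. Chen, K.-M. Chung, C.-Y. Lai, S. Vadhan, X. Wu. Computational notions of quantum min-entropy. arXiv:1704.07309.
- [CDV24] S. Casacuberta, C. Dwork, S. Vadhan. Complexity-theoretic implications of multicalibration. STOC 2024.
- [Dri04] M. Dritschel. On factorization of trigonometric polynomials. *Integral Equations Operator Theory* 49, 2004.
- [GPT26] P. Gopalan, M. Prabhakaran, P. Tankala. Universal hardness from masking channels. arXiv:2611.05296.
- [GSLW19] A. Gilyén, Y. Su, G. H. Low, N. Wiebe. Quantum singular value transformation and beyond. STOC 2019; arXiv:1806.01838.
- [HKRR18] Ú. Hébert-Johnson, M. Kim, O. Reingold, G. Rothblum. Multicalibration: calibration for the (computationally-identifiable) masses. ICML 2018.
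- [Hol05] T. Holenstein. Key agreement from weak bit agreement. STOC 2005.
- [HV25] L. Hu, S. Vadhan. Generalized and unified equivalences between hardness and pseudoentropy. TCC 2025.
- [Imp95] R. Impagliazzo. Hard-core distributions for somewhat hard problems. FOCS 1995.
- [JLS18] Z. Ji, Y.-K. Liu, F. Song. Pseudorandom quantum states. CRYPTO 2018.
- [JW09] R. Jain, J. Watrous. Parallel approximation of non-interactive zero-sum quantum games. CCC 2009.
- [Kav12] A. Kavruk. The weak expectation property and Riesz interpolation. arXiv:1201.5414.
- [KRS09] R. König, R. Renner, C. Schaffner. The operational meaning of min- and max-entropy. *IEEE Trans. Inf. Theory* 55, 2009.
- [KSV02] A. Kitaev, A. Shen, M. Vyalyi. *Classical and Quantum Computation.* AMS, 2002.
- [LFKN92] C. Lund, L. Fortnow, H. Karloff, N. Nisan. Algebraic methods for interactive proof systems. *J. ACM* 39, 1992.
- [MW05] C. Marriott, J. Watrous. Quantum Arthur–Merlin games. *Comput. Complexity* 14, 2005.
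- [Sha92] A. Shamir. IP = PSPACE. *J. ACM* 39, 1992.
- [TCR09] M. Tomamichel, R. Colbeck, R. Renner. A fully quantum asymptotic equipartition property. *IEEE Trans. Inf. Theory* 55, 2009.
- [Tro12] J. Tropp. User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* 12, 2012.
- [TSSR11] M. Tomamichel, C. Schaffner, A. Smith, R. Renner. Leftover hashing against quantum side information. *IEEE Trans. Inf. Theory* 57, 2011.
- [TTV09] L. Trevisan, M. Tulsiani, S. Vadhan. Regularity, boosting, and efficiently simulating every high-entropy distribution. CCC 2009.
- [VZ12] S. Vadhan, C. J. Zheng. Characterizing pseudoentropy and simplifying pseudorandom generator constructions. STOC 2012.
- [Zhe14] J. Zheng. *A Uniform Min-Max Theorem and Characterizations of Computational Randomness.* PhD thesis, Harvard University, 2014.

## A Circuits for Efficient Operators

We prove Lemma 2.3 using two published results.

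- **Polynomial transformation** [GSLW19, Corollary 18 of the full version]. Let $Y'=\langle0|U|0\rangle$ be Hermitian. Let $p$ be an even or odd real polynomial of degree $D\ge1$ with $|p|\le1$ on $[-1,1]$. Then $p(Y')=\langle0|U'|0\rangle$ for a circuit $U'$ of size $O(D\cdot\mathrm{size}(U))$ that uses $U$ only as a subroutine.
- **Jackson's theorem.** A $c$-Lipschitz function on $[-1,1]$ is uniformly within $\zeta$ of a polynomial of degree $O(1+c/\zeta)$.

*Part 1.* Run the test, copy the negation of its output to a fresh qubit, and run the test backwards. This block-encodes its acceptance operator with normalization $1$.

For products, apply the encodings in sequence on separate ancillas. For linear combinations, apply them under the control of an index register in superposition. A matrix of polynomial dimension has a block encoding with polynomially many gates. To take a block, treat the relevant register as an ancilla and relabel its basis states.

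*Part 2.* Averaging an encoding with its adjoint, we may assume that $Y'=\langle0|U|0\rangle$ is Hermitian. Approximate $y\mapsto f(ay)$ on $[-1,1]$ to within $\zeta/2$ by a polynomial $p$ of degree $D=\mathrm{poly}(\kappa)/\zeta$. Its even and odd parts are bounded by $\mathrm{poly}(\kappa)$. Rescale them, implement each, and add the results to encode $p(Y')$.

For Hermitian contractions $H,H'$, the Chebyshev recurrence gives $\|T_j(H)-T_j(H')\|\le j^2\|H-H'\|$. The Chebyshev coefficients of $p$ have magnitude at most $2\|p\|_\infty$. Hence
$$\|p(Y')-p(Y/a)\|\le2D^3\|p\|_\infty\|Y'-Y/a\| .$$
This is at most $\zeta/2$ once the inner error is a small enough inverse polynomial.

*Part 3.* Encode $2Y-I$ by a Hermitian block $Y'$ with $\|aY'-(2Y-I)\|\le\zeta/2$. Approximate the odd function $y\mapsto\max(-1,\min(1,ay))$ to within $\zeta/2$ by an odd polynomial $p$ bounded by $1$. Such a $p$, of degree $O(1+a/\zeta)$, is obtained by taking the odd part of a Jackson approximant and rescaling slightly.

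Clipping changes $aY'$ by at most $\zeta/2$, so $\|p(Y')-(2Y-I)\|\le3\zeta/2$. The Hadamard test on the encoding of $p(Y')$ has acceptance operator $(I+p(Y'))/2$, which is within $\zeta$ of $Y$. ∎
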